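\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\begin{center}
{\LARGE\bf Compact $SL(2,\HH)$-manifolds and\\[2mm]
the quaternionic Calabi conjecture}
\end{center}
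\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $M$ be a compact hypercomplex manifold of real dimension 8 whose Obata connection preserves a volume form. We prove that this connection also preserves a non-zero semi-positive quaternionic Hermitian form. In particular, the holonomy of a compact manifold is never equal to $SL(2,\HH)$ or $Sp(1,1)$. We deduce a classification: a finite cover of $M$ is hyperk\"ahler, a nilmanifold, or a Seifert torus bundle over a hyperk\"ahler orbifold. The holonomy theorem is then used to solve the quaternionic Monge--Amp\`ere equation on $M$, for every hyperhermitian metric and every smooth volume form. This proves the Alesker--Verbitsky conjecture in dimension 8, the first dimension where the equation is non-linear.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Quaternionic plurisubharmonic functions}

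In the theory of Harvey and Lawson \cite{HL}, a function is plurisubharmonic if its Hessian has non-negative trace on each plane of a distinguished family. Verbitsky \cite{V:q} studied the family of complex $q$-planes on a K\"ahler manifold. One of his aims was to replace coordinate arguments by positivity and Stokes' formula, which remain available in quaternionic geometry, where flat coordinates usually do not exist. We work with the family of quaternionic lines, and apply the same two tools to sections of a vector bundle.

All manifolds are connected. A {\bf hypercomplex manifold} is a manifold $M$, $\dim_\R M=4n$, with complex structures $I,J,K$ satisfying $IJ=-JI=K$. It has a unique torsion-free connection $\nabla$ preserving $I,J,K$, the {\bf Obata connection} \cite{Ob}. We call $M$ an {\bf $SL(n,\HH)$-manifold} if the holonomy of $\nabla$ lies in $SL(n,\HH)$, that is, if $\nabla$ preserves a volume form.

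Let $V$ be the bundle of {\bf quaternionic Hermitian forms}, the real symmetric forms on $TM$ invariant under $I,J,K$. Its positive definite sections are the {\bf hyperhermitian metrics}. A bilinear form $S$, possibly with values in a vector bundle, gives a quaternionic Hermitian form $[S]$:
\[
[S](\xi,\xi)=\sum_{L\in\{1,I,J,K\}}S(L\xi,L\xi).
\]
The {\bf quaternionic Hessian} of a function or a tensor $\sigma$ is $\Hess\sigma:=[\nabla^2\sigma]$. A function is {\bf plurisubharmonic} if its quaternionic Hessian is semi-positive \cite{AV1}.

\subsection{The quaternionic Calabi problem}

Each $\alpha\in V$ defines a $(2,0)$-form on $(M,I)$, by $\Omega_\alpha(X,Y)=\alpha(X,JY)$ for $X,Y\in T^{1,0}M$. Under this correspondence, $\frac12\Hess$ becomes the operator $\partial\partial_J$ (Claim \ref{ddJ}). A hyperhermitian metric $g$ is called {\bf HKT} if $\partial\Omega_g=0$. The following analogue of the Calabi conjecture has guided the subject since 2008.

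\begin{conjecture}[Alesker--Verbitsky, \cite{AV2}]\label{conj}
Let $(M,g)$ be a compact HKT manifold, $\dim_\R M=4n$, with a nowhere vanishing holomorphic $(2n,0)$-form $\Theta$ on $(M,I)$. Let $f$ be a smooth function with $\int_M(e^f-1)\Omega_g^n\wedge\overline\Theta=0$. Then the equation
\[
(\Omega_g+\partial\partial_J\phi)^n=e^f\Omega_g^n
\]
has a smooth solution $\phi$.
\end{conjecture}

A manifold satisfying these hypotheses is an $SL(n,\HH)$-manifold \cite{V:can}. For $n=1$ the equation is linear.

\begin{theorem}\label{introCY}
Conjecture \ref{conj} is true for $n=2$.
\end{theorem}

This is a part of Theorem \ref{CY}, which covers non-HKT metrics as well. An HKT metric $g$ with $\Omega_g^n$ parallel is balanced \cite{V:bal}, so we obtain the following.

\begin{corollary}
Every compact HKT manifold of real dimension 8 with holomorphically trivial canonical bundle admits a balanced HKT metric.
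\end{corollary}

\subsection{Holonomy and classification}

The obstacle in Conjecture \ref{conj} is the second order estimate. It is known when $\nabla$ preserves a metric \cite{DS}. In general, the derivatives of the background metric produce terms which Yau's argument does not absorb. We overcome this by a global theorem, which says that compactness forces $\nabla$ to preserve a metric, possibly a degenerate one.

\begin{theorem}\label{hol}
On a compact $SL(2,\HH)$-manifold, the bundle $V$ has a non-zero, semi-positive, parallel section. Equivalently, the holonomy of the Obata connection is conjugate to a subgroup of $Sp(2)$ or of $(Sp(1)\times Sp(1))\ltimes\HH$.
\end{theorem}

No HKT metric is assumed here.

\begin{corollary}
No torsion-free connection on a compact 8-manifold has holonomy equal to $SL(2,\HH)$ or $Sp(1,1)$, acting on $\HH^2$ in the standard way.
\end{corollary}

The method also gives a quaternionic counterpart of Kodaira's classification of compact complex surfaces with trivial canonical bundle.

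\begin{theorem}\label{class}
Let $M$ be a compact $SL(2,\HH)$-manifold. Then at least one of the following holds.
\begin{description}
\item[(i)] The hypercomplex structure of $M$ admits a hyperk\"ahler metric.
\item[(ii)] A finite cover of $M$ is a 2-step nilmanifold with a left-invariant hypercomplex structure.
\item[(iii)] A finite cover of $M$ has a locally free action of the torus $T^4$, which preserves $I,J,K$ and has quaternionic orbits. The quotient, with the induced hypercomplex structure, is a hyperk\"ahler 4-orbifold.
\end{description}
\end{theorem}

The proofs rest on the isomorphism $SL(2,\HH)\cong Spin(1,5)$. For $n=2$ the determinant is a parallel Lorentzian form on $V$, and the metrics of unit volume form a bundle of hyperbolic 5-spaces. The Hessian of a section of $V$ lies in $V\otimes V$, and the fact that the two factors coincide gives us two integral identities. Together they show that a harmonic section of the hyperbolic bundle is parallel (Section \ref{S2}). If there is no harmonic section, then $V$ has a parallel null line (Section \ref{S3}), and the same identities show that this line has a parallel section (Section \ref{S4}). The argument is specific to $n=2$, and we do not settle Conjecture \ref{conj} for $n\geq3$.

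\subsection{Related results}

The $C^0$ estimate for the quaternionic Monge--Amp\`ere equation was proved in \cite{AV2}, and extended in \cite{AS} and \cite{Sr}. Smooth solutions were obtained by Alesker in the presence of a flat hyperk\"ahler metric \cite{Al}, and by Dinew and Sroka on hyperk\"ahler manifolds \cite{DS}. Gentili and Vezzoni treated torus-invariant data on 8-dimensional nilmanifolds \cite{GV1} and, recently, locally conformally hyperk\"ahler manifolds \cite{GV2}. Continuous solutions exist on locally flat HKT manifolds \cite{GTV}. In each of these existence results, a special form of the Obata connection is assumed.

Grantcharov, Lejmi and Verbitsky developed the analogy between $SL(2,\HH)$-manifolds and complex surfaces, and found a cohomological criterion for the existence of an HKT metric \cite{GLV}. The nilpotent groups in Theorem \ref{class} (ii) were classified by Dotti and Fino \cite{DF}, and examples of type (iii) come from Swann's twist construction \cite{Sw}. The parallel volume form cannot be dropped from Theorem \ref{hol}, because $SU(3)$ has a hypercomplex structure with holonomy $GL(2,\HH)$ \cite{So}.

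Several ideas are borrowed from complex geometry. The first integral identity is a version of the Siu--Sampson formula \cite{Siu,Sa}, which was applied to non-K\"ahler manifolds in \cite{JY,CT}. Section \ref{S3} is modelled on the theorems of Donaldson and Corlette \cite{Do,Co}, with a perturbation in the spirit of Uhlenbeck and Yau \cite{UY}. Subsection \ref{posdeg} uses Lamari's duality argument \cite{La}, and adapts ideas of Demailly and Touzet on foliations with pseudoeffective conormal bundle \cite{De,To}. The estimate of Section \ref{S6} is a perturbation of the hyperk\"ahler case \cite{Al,DS}.

\section{The quaternionic Hessian}\label{S2}

\subsection{Curvature of the Obata connection}

Let $R$ be the curvature of $\nabla$. Sums over $L$ run through $1,I,J,K$. The identities of this subsection are essentially known (compare \cite{AV1,So,DS}).

\begin{claim}\label{curv}
On any hypercomplex manifold:
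\begin{description}
\item[(i)] $R(Lx,Ly)=R(x,y)$ for each $L$;
\item[(ii)] $\sum_LR(L\xi,y)L\xi=0$ for all $\xi,y$;
\item[(iii)] for any function $\phi$, the tensor $\Hess\Hess\phi\in V\otimes V$ is symmetric.
\end{description}
\end{claim}

\begin{proof}
If $X,Y\in T^{0,1}M$ and $Z\in T^{1,0}M$, then $R(X,Y)Z$ has type $(1,0)$. By the Bianchi identity it also has type $(0,1)$, so it vanishes. Since $R(X,Y)$ commutes with $J$, we get $R(X,Y)=0$. The same argument applies to $J$ and $K$, which proves (i).

The Bianchi identity for $\xi,I\xi,y$ gives
\[
R(\xi,y)\xi+R(I\xi,y)I\xi=-IR(\xi,I\xi)y.
\]
Add the same formula for $J\xi$. By (i), $R(J\xi,K\xi)=-R(\xi,I\xi)$, and (ii) follows.

For (iii), let $e$ run through the four vectors $L\xi$, and $e'$ through the four vectors $L\xi'$. By (ii), $\sum\nabla^3\phi(y,e',e')=\sum\nabla^3\phi(e',y,e')$ identically. Differentiating, and then exchanging $\xi$ and $\xi'$, we find
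\begin{align*}
\sum\nabla^4\phi(e,e,e',e')&=\sum\nabla^4\phi(e,e',e,e'),\\
\sum\nabla^4\phi(e',e',e,e)&=\sum\nabla^4\phi(e',e,e,e').
\end{align*}
The difference is $-\sum\nabla^2\phi(R(e,e')e,e')-\sum\nabla^2\phi(e,R(e,e')e')$, which is zero by (ii).
\end{proof}

For a tensor $\sigma$, define a tensor-valued $(1,0)$-form by $\partial_J\sigma(X)=\nabla_{JX}\sigma$. Other conventions differ from ours by constant factors, which do not affect the results. On tensor-valued $(p,0)$-forms, $\partial$ denotes the $(1,0)$-part of the covariant exterior derivative. By Claim \ref{curv} (i), $\partial^2=0$.

\begin{claim}\label{ddJ}
We have $\partial\partial_J\sigma=\frac12\Omega_{\Hess\sigma}$.
\end{claim}

\begin{proof}
For $X,Y\in T^{1,0}M$, we have $\partial\partial_J\sigma(X,Y)=\nabla^2\sigma(X,JY)-\nabla^2\sigma(Y,JX)$. The skew part of $\nabla^2\sigma$ does not contribute, because $R(X,JY)=R(Y,JX)$. The symmetric part $S$ contributes $S(X,JY)-S(JX,Y)=\frac12[S](X,JY)$.
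\end{proof}

\subsection{The Lorentzian form}

From now on, $M$ is a compact $SL(2,\HH)$-manifold. Fix a parallel $(4,0)$-form $\Theta$ such that $\Omega_h^2$ is a positive multiple of $\Theta$ for $h>0$. Unless another measure is indicated, integrals are taken over $M$ with respect to $\Theta\wedge\overline\Theta$. The formula
\[
\Omega_\alpha\wedge\Omega_\beta=\la\alpha,\beta\ra\,\Theta
\]
defines a parallel symmetric form on $V$. In a suitably normalized quaternionic frame, $\alpha$ is a Hermitian $2\times2$ matrix, and $\la\alpha,\alpha\ra=\alpha_{11}\alpha_{22}-|\alpha_{12}|^2$. The next claim is read off from this expression.

\begin{claim}\label{lin}
The form $\la\cdot,\cdot\ra$ has signature $(1,5)$, and the semi-positive forms make up one half of its closed light cone. Moreover:
\begin{description}
\item[(i)] if $\alpha,\beta\geq0$, then $\la\alpha,\beta\ra\geq0$;
\item[(ii)] if $h>0$ and $\la h,h\ra=1$, then $\la\alpha,h\ra=\frac18\tr_h\alpha$, and $h^\perp$ is negative definite;
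\item[(iii)] if $\nu\geq0$ is null and non-zero, then $\ker\nu$ is a quaternionic line, and $\la\alpha,\nu\ra$ is a positive multiple of $\alpha(v,v)$, where $0\neq v\in\ker\nu$.
\end{description}
\end{claim}

On a negative definite subspace we write $|x|^2=-\la x,x\ra$. We give $V\otimes V$ the product form $\la\alpha\otimes\sigma,\beta\otimes\tau\ra=\la\alpha,\beta\ra\la\sigma,\tau\ra$. It is positive definite on a product of two negative definite subspaces. We also put $\Tr(\alpha\otimes\sigma)=\la\alpha,\sigma\ra$. In $\Hess\sigma\in V\otimes V$, the first factor carries the derivatives.

A {\bf unit metric} is a section $h>0$ of $V$ with $\la h,h\ra=1$. In Sections \ref{S2}--\ref{S5} we fix a unit metric $g$, and let
\[
\Delta:=\tr_g\nabla^2=2\la\Hess(\cdot),g\ra,
\]
where $g$ is paired with the first factor.

A section $k>0$ of $V$ is called {\bf Gauduchon} if $\int\la\Hess f,k\ra=0$ for all functions $f$. Recall that the image of a scalar second order elliptic operator without zero order term is the annihilator of a smooth positive density (see \cite{Ga}). Hence $\rho g$ is Gauduchon for some function $\rho>0$. With $d\mu:=\rho\,\Theta\wedge\overline\Theta$, the image of $\Delta$ on functions consists of the functions of $\mu$-mean zero.

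\subsection{Two integral identities}

\begin{proposition}
For any sections $\sigma,\tau$ of $V$,
\begin{align}
\int\la\Hess\sigma,\Hess\tau\ra&=0,\label{I}\\
\int\Tr\Hess\sigma&=0.\label{II}
\end{align}
The first identity also holds when $\sigma,\tau$ are functions.
\end{proposition}

\begin{proof}
By Claim \ref{ddJ} and the equation $\partial^2=0$,
\[
\tfrac14\la\Hess\sigma,\Hess\tau\ra\,\Theta=\la\partial\partial_J\sigma\wedge\partial\partial_J\tau\ra=\partial\gamma,
\qquad \gamma:=\la\partial_J\sigma\wedge\partial\partial_J\tau\ra.
\]
The form $\overline\Theta$ is closed and has type $(0,4)$, so $\partial\gamma\wedge\overline\Theta=d(\gamma\wedge\overline\Theta)$. This gives \eqref{I}. The integrand in \eqref{II} is a parallel contraction of $\nabla(\nabla\sigma)$, so it equals $\tr\nabla Y$ for a vector field $Y$. Since $\nabla$ is torsion-free and preserves the volume, this is a divergence.
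\end{proof}

\begin{definition}
A unit metric $h$ is {\bf harmonic} if $\Delta h$ is proportional to $h$ at each point.
\end{definition}

\begin{theorem}\label{rigid}
A harmonic unit metric is parallel.
\end{theorem}

\begin{proof}
Write $\Hess h=\alpha\otimes h+\beta$, with $\beta\in V\otimes h^\perp$. Differentiating $\la h,h\ra=1$ twice gives
\[
\alpha(\xi,\xi)=\sum_L|\nabla_{L\xi}h|^2\geq0.
\]
Harmonicity means that $\beta\in g^\perp\otimes h^\perp$, where the product form is positive definite. By \eqref{I}, $\int(\la\alpha,\alpha\ra+\la\beta,\beta\ra)=0$. Both terms are non-negative, so $\beta=0$. Now \eqref{II} reads $\int\la\alpha,h\ra=0$. Therefore $\alpha=0$, and $\nabla h=0$.
\end{proof}

\section{Existence of harmonic metrics}\label{S3}

\subsection{The main statement}

For a 1-form $b$, put $Db:=[\nabla b]$ and $b^2:=[b\otimes b]$. Then $D(df)=\Hess f$, and $b^2$ is semi-positive and null.

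Let $\ell\subset V$ be a parallel line subbundle consisting of null vectors. A {\bf gauge} is a nowhere zero section $\nu\geq0$ of $\ell$. Write
\[
\nabla\nu=a\otimes\nu,\qquad p:=Da.
\]
Replacing $\nu$ by $e^f\nu$ replaces $p$ by $p+\Hess f$. For $k$ Gauduchon, the {\bf degree} $\deg_k\ell:=\int\la p,k\ra$ is therefore independent of the gauge.

\begin{theorem}\label{dich}
Either $M$ has a harmonic unit metric, or $V$ has a parallel null line subbundle $\ell$ with $\deg_{\rho g}\ell\geq0$.
\end{theorem}

We give the full proof, because $\nabla$ is not flat and $\Delta$ is not self-adjoint.

\subsection{The perturbed equation}

For a unit metric $h$, let $u:=\la h,g\ra\geq1$ and $e:=|\nabla h|^2$. Here and below, a repeated derivative is summed over a $g$-orthonormal frame. For $0<\epsilon\leq1$, consider the equation
\begin{equation}\label{pert}
\Delta h+\epsilon g=(e+\epsilon u)h.
\end{equation}
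It says that the projection of $\Delta h+\epsilon g$ to $h^\perp$ vanishes. Put
\[
\nu:=h/u,\qquad Z:=\nabla\nu+\la\nu,\nabla g\ra\nu=u^{-1}\big(\nabla h-\la\nabla h,g\ra\nu\big).
\]
The section $\nu-g$ lies in the unit ball of $g^\perp$. The form $Z$ takes values in $g^\perp$, and $u^2|Z|^2=e-u^{-2}\la\nabla h,g\ra^2$. For a solution of \eqref{pert} we have
\begin{equation}\label{Du}
\Delta u=(e+\epsilon u)u-\epsilon+2\la\nabla h,\nabla g\ra+\la h,\Delta g\ra.
\end{equation}
Using $du=\la\nabla h,g\ra+\la h,\nabla g\ra$, we obtain
\begin{equation}\label{logu}
\Delta\log u=u^2|Z|^2+2\la Z,\nabla g\ra+\epsilon(u-u^{-1})+\la\nu,\Delta g\ra-\la\nu,\nabla g\ra^2.
\end{equation}
In particular, with $C$ independent of $\epsilon$ and $h$,
\begin{equation}\label{logu2}
\Delta\log u\geq\tfrac12u^2|Z|^2+\epsilon(u-u^{-1})-C.
\end{equation}

\begin{lemma}\label{exist}
Equation \eqref{pert} has a smooth solution $h_\epsilon$. All its derivatives are bounded in terms of $\max u$, uniformly in $\epsilon$.
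\end{lemma}

\begin{proof}
We start with the bounds, allowing the constants to depend on $\max u$. The operator $\Delta$ is the Levi-Civita Laplacian of $g$, coupled with $V$, plus a derivative along a fixed vector field. For this computation, use the Levi-Civita connection on $T^*M$. Commuting derivatives gives $\Delta\nabla h=\nabla\Delta h+O(1+\sqrt e)$. The component of $\nabla_i\nabla_jh$ along $h$ is $-\la\nabla_ih,\nabla_jh\ra h$, and $\sum_{i,j}\la\nabla_ih,\nabla_jh\ra^2\leq e^2$. Therefore
\begin{align*}
\tfrac12\Delta e&=-\la\nabla^2h,\nabla^2h\ra-\la\Delta\nabla h,\nabla h\ra\\
&\geq-e^2+(e+\epsilon u)e-C(1+e)\geq-C(1+e).
\end{align*}
By \eqref{Du}, $\Delta u\geq e/2-C$. The maximum principle, applied to $e+C'u$ with $C'$ large, bounds $e$. Then $\Delta h$ is bounded, and linear elliptic estimates bound all derivatives of $h$.

For existence, choose a connection on $V$ which preserves $\la\cdot,\cdot\ra$ and $g$, and join it to $\nabla$ by a segment. Keep the connection on $TM$ fixed. At the start of the segment, $h=g$ solves \eqref{pert}. The computations above hold uniformly along the segment, and \eqref{logu2} gives $\max u\leq C/\epsilon$. So the set of parameters with a solution is closed.

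To see that it is open, linearize at a solution. We get an elliptic operator of index zero on $h^\perp$, namely $w\mapsto\Delta w-\la\Delta w,h\ra h-(e+\epsilon u)w$. Since $\la\nabla w,h\ra=-\la w,\nabla h\ra$, an element of its kernel satisfies
\[
\tfrac12\Delta|w|^2\geq(e+\epsilon u)|w|^2-\la w,\nabla h\ra^2\geq\epsilon u|w|^2.
\]
Hence $w=0$, and the implicit function theorem applies.
\end{proof}

\subsection{Passing to the limit}

\begin{proof}[Proof of Theorem \ref{dich}]
Let $\epsilon\to0$. If $\max u_\epsilon$ is bounded along a subsequence, Lemma \ref{exist} gives a harmonic unit metric in the limit.

Otherwise $\max u_\epsilon\to\infty$. We have $\Delta\log u_\epsilon\geq-C$, so the weak Harnack inequality bounds $\max\log u_\epsilon-\log u_\epsilon$ in $L^s$ for some $s>0$. Thus $u_\epsilon\to\infty$ in measure. Integrating \eqref{logu2} against $\mu$ gives $\int u_\epsilon^2|Z_\epsilon|^2\leq C$. Consequently $\nu_\epsilon$ is bounded in $W^{1,2}$, and
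\[
\int|Z_\epsilon|\leq C\Big(\int u_\epsilon^{-2}\Big)^{1/2}\longrightarrow0.
\]
A subsequence of $\nu_\epsilon$ converges in $L^2$ to a bounded section $\nu\geq0$ which satisfies
\[
\la\nu,g\ra=1,\qquad\la\nu,\nu\ra=0,\qquad\nabla\nu=-\la\nu,\nabla g\ra\nu.
\]
The last equation shows that $\nu$ is smooth and spans a parallel line bundle $\ell$, with $a=-\la\nu,\nabla g\ra$.

Applying $\Delta$ to $\la\nu,g\ra=1$, we find $2\la p,g\ra=\la\nu,\nabla g\ra^2-\la\nu,\Delta g\ra$. Now integrate \eqref{logu} against $\mu$, discard the non-negative terms $u^2|Z|^2$ and $\epsilon(u-u^{-1})$, and pass to the limit. This gives $\int\la p,g\ra\,d\mu\geq0$.
\end{proof}

\section{Parallel null lines}\label{S4}

\subsection{The main statement}

By Theorems \ref{rigid} and \ref{dich}, the following result completes the proof of Theorem \ref{hol}.

\begin{theorem}\label{null}
A parallel null line subbundle $\ell\subset V$ with $\deg_{\rho g}\ell\geq0$ has a non-zero parallel section.
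\end{theorem}

Let $F\subset TM$ be the kernel of a gauge. It is a parallel quaternionic line subbundle, so it is tangent to a foliation with totally geodesic leaves. The bundle $\ell$ consists of all quaternionic Hermitian forms on $TM/F$.

\begin{claim}\label{proj}
For $v\in F$, the operators $R(v,x)$ act trivially on $TM/F$. Each local leaf space $B$ is a hypercomplex 4-manifold, and its Obata connection pulls back to $\nabla$ on $TM/F$.
\end{claim}

\begin{proof}
By the Bianchi identity, $b(x,y):=R(v,x)y\bmod F$ is symmetric. It is $\HH$-linear in $y$, hence in both arguments. Then $IJ\,b(x,y)=b(Ix,Jy)=JI\,b(x,y)$, so $b=0$. Along $F$, the connection on $TM/F$ is the Bott connection, because $\nabla$ is torsion-free. Hence $I,J,K$ descend to $B$, and the vanishing of $b$ allows the connection to descend too.
\end{proof}

A function, or a section of $\ell^{\pm1}$, is called {\bf basic} if its derivative along $F$ vanishes. It then descends to the local leaf spaces.

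\subsection{Complementary null sections}\label{compl}

The bundle $W:=\ell^\perp/\ell$ has a connection and a parallel negative definite form, and $V/\ell^\perp=\ell^{-1}$. For a gauge $\nu$ we have
\begin{equation}\label{hessnu}
\Hess\nu=(a^2+p)\otimes\nu,\qquad\Hess\nu^{-1}=m\otimes\nu^{-1},\qquad m:=a^2-p.
\end{equation}
Choose a null section $\nu'$ of $V$ with $\la\nu,\nu'\ra=1$. It is semi-positive, and we identify $W$ with $\{\nu,\nu'\}^\perp$. Then $\nabla\nu'=-a\otimes\nu'+\psi$ for a $W$-valued 1-form $\psi$. Differentiating $\la\nu',\nu'\ra=0$ twice, we get
\begin{equation}\label{hessnu'}
\Hess\nu'=m\otimes\nu'+\beta+r\otimes\nu,\qqu\beta\in V\otimes W,\qquad r(\xi,\xi)=\sum_L|\psi(L\xi)|^2.
\end{equation}
Apply \eqref{I} to the pairs $(\nu,\nu')$ and $(\nu',\nu')$, and \eqref{II} to $\nu'$. Since $a^2$ is null, the result is
\begin{align}
\int\la p,p\ra&=0,\label{pp}\\
\int\big(2\la m,r\ra+\la\beta,\beta\ra\big)&=0,\label{N1}\\
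\int\big(\la m,\nu'\ra+\Tr\beta+\la r,\nu\ra\big)&=0.\label{N2}
\end{align}

The section $\nu'$ is determined by its image in $V/\ell$, and this image can be changed by an arbitrary section $w$ of $W$. Reducing \eqref{hessnu'} modulo $\ell$, we see that such a change acts on $\beta$ by
\begin{equation}\label{change}
\beta\longmapsto\beta+\Hess w-m\otimes w.
\end{equation}

\begin{lemma}\label{key}
Suppose that $m=\chi\nu$ in some gauge of class $C^{10}$, where $\chi\geq0$ is a function. Then $\chi=0$.
\end{lemma}

\begin{proof}
Assume $\chi\not\equiv0$. The operator $w\mapsto\Delta w-2\la m,g\ra w$ on $W$ has index zero. An element of its kernel satisfies
\[
\tfrac12\Delta|w|^2=|\nabla w|^2+2\la m,g\ra|w|^2.
\]
Integration against $\mu$ shows that $w$ is parallel and vanishes somewhere. So the operator is invertible, and by \eqref{change} we can choose $\nu'$ with $\beta\in g^\perp\otimes W$. Both terms in \eqref{N1} are then non-negative, which gives $\beta=0$. Now \eqref{N2} reads $\int(\chi+\la r,\nu\ra)=0$. As $\la r,\nu\ra\geq0$, this is a contradiction.
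\end{proof}

\subsection{The case of degree zero}

Suppose that $\deg_k\ell=0$ for some Gauduchon metric $k$. Then there is a gauge with $\la p,k\ra=0$ at every point. Since $k^\perp$ is negative definite, \eqref{pp} gives $p=0$. By \eqref{II} and \eqref{hessnu}, $\int\la a^2,\nu\ra=0$, so $a$ vanishes on $F$. Hence $m=a^2$ is a non-negative multiple of $\nu$. Lemma \ref{key} gives $a=0$, which proves Theorem \ref{null} in this case.

\begin{remark}
This is the only case needed for Theorem \ref{introCY}. Indeed, $da$ is the curvature of $\ell$, so it is invariant under $I,J,K$. The computation in Claim \ref{ddJ} then shows that $\Omega_p$ is $\partial$-exact. An HKT metric $k$ is therefore Gauduchon, with $\deg_k\ell=0$.
\end{remark}

\subsection{The case of positive degree}\label{posdeg}

The Gauduchon metrics form a convex set, and $\deg_{\rho g}\ell\geq0$. So we may now assume that $\deg_k\ell>0$ for all Gauduchon $k$. We shall again produce a parallel section, which shows that this case does not occur.

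\medskip\noindent{\bf Step 1. There is a function $f\in L^1$, bounded above, with $p+\Hess f\geq0$ in the sense of distributions.}

Let $E\subset C^\infty(M,V)$ be the kernel of the formal adjoint $\Hess^*:C^\infty(M,V)\to C^\infty(M)$. The subspace $E_0=\{k\in E:\int\la p,k\ra=0\}$ does not meet the open convex cone of positive definite sections. By the Hahn--Banach theorem, some non-zero $V$-valued distribution $S\geq0$ annihilates $E_0$. It is positive on $\rho g$, so after rescaling $S$ we may assume that $S-p$ annihilates $E$.

The operator $\Hess^*$ is elliptic on the multiples of $g$, so its image is closed and has finite codimension. It follows that $S-p=\Hess f$ for a distribution $f$. Since $\Delta f\geq-C$, this distribution is an integrable function, bounded above.

\medskip\noindent{\bf Step 2. For any such $f$, the bounded section $\eta=e^f\nu$ is basic in the sense of distributions.}

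By Claim \ref{lin} (iii), $\Delta_F:=\la\Hess(\cdot),\nu\ra$ is an elliptic operator along the leaves, without zero order term. In a foliated chart, choose a smooth basic gauge $\nu_0$ and write $\eta=e^t\nu_0$. Then
\[
\Delta_Ft=\la p+\Hess f,\nu\ra\geq0,\qquad\Tr\Hess\eta=(\nu_0/\nu)\,\Delta_Fe^t.
\]
By Fubini's theorem, $t$ is subharmonic on almost every plaque, and hence so is $e^t$. Thus $\Tr\Hess\eta$ is a non-negative distribution on $M$. Its integral vanishes by \eqref{II}, so it is zero.

On almost every plaque, $e^t$ is therefore harmonic, hence smooth and positive. There we have $0=\Delta_Ft+\la(dt)^2,\nu\ra$, and both terms are non-negative. So $t$ is constant on almost every plaque.

\medskip\noindent{\bf Step 3. For every $j$ there is a basic gauge of class $C^j$.}

For a bounded basic section $\eta$ of $\ell$ and a 1-form $b$ of class $W^{1,2}$,
\begin{equation}\label{closed}
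\int\la Db,\eta\ra=0.
\end{equation}
Indeed, by Claim \ref{lin} (iii), integration by parts produces only derivatives of $\eta$ along $F$.

Take $\eta$ from Step 2. As $\deg_{\rho g}\ell>0$, there are a constant $\lambda>0$ and a function $f_1$, lying in $W^{2,s}$ for all $s<\infty$, such that
\[
\gamma:=p+\Hess f_1-\lambda\eta\in g^\perp.
\]
Formula \eqref{pp} holds in every gauge, so by approximation it holds for $p+\Hess f_1=D(a+df_1)$. Together with \eqref{closed} and $\la\eta,\eta\ra=0$, this gives $\int\la\gamma,\gamma\ra=0$. Hence $\gamma=0$, and $p+\Hess f_1\geq0$.

By Step 2, $e^{f_1}\nu$ is a basic gauge, of class $C^{1,1/2}$. Repeat the construction with this gauge in place of $\eta$. By the Schauder estimates, each repetition gains two derivatives.

From now on $\nu$ is a basic gauge of class $C^j$, with $j$ large. The remaining steps lose only a bounded number of derivatives.

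\medskip\noindent{\bf Step 4. Elliptic theory for basic functions.}

For a basic function $\phi$ we have $\Hess\phi=(\Delta_B\phi)\nu$, where $\Delta_B$ is an elliptic operator on the local leaf spaces. We claim that $\Delta_B$ is Fredholm of index zero on H\"older spaces of basic functions. By the maximum principle, its kernel consists of constants, and its image does not contain $1$.

Given a basic function $\chi$, choose a constant $c$ and a function $\phi$ on $M$ with $\gamma:=\Hess\phi-(\chi-c)\nu\in g^\perp$. By \eqref{I} and \eqref{closed}, $\int\la\gamma,\gamma\ra=0$, so $\gamma=0$. In particular $\la\Hess\phi,\nu\ra=0$. Formula \eqref{closed} with $b=\phi\,d\phi$ now gives $\int\la(d\phi)^2,\nu\ra=0$. Thus $\phi$ is basic and $\Delta_B\phi=\chi-c$, which proves the claim.

If $s$ is a basic section of $\ell^{-1}$, then $\Hess s$ is a section of the trivial bundle $\ell\otimes\ell^{-1}$. Denote this basic function by $\square s$. Trivializing $\ell^{-1}$ by $\nu^{-1}$, we regard $\square$ as an operator on basic functions. It differs from $\Delta_B$ by lower order terms, so its index is zero. By the maximum principle, $C-\square$ is invertible for a large constant $C$. Its inverse takes non-zero non-negative functions to strictly positive ones.

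\medskip\noindent{\bf Step 5. A Bochner formula on the leaf space.}

Since $\square$ has index zero, there is a basic section $s\not\equiv0$ of $\ell^{-1}$ for which $\square s$ is constant. If $\nabla s=0$, we are done. Otherwise $s_1:=(\nabla s)^2$ is a non-zero, non-negative basic section of $\ell\otimes\ell^{-2}=\ell^{-1}$.

We compute $\square s_1$ on a local leaf space $B$. At a given point, use a frame $(e_i)=(\xi,I\xi,J\xi,K\xi)$, and trivialize $\ell$ by the metric for which it is orthonormal. The curvature $\varpi$ of $\ell^{-1}$ is closed. It is invariant under $I,J,K$, that is, anti-self-dual. Hence $\sum_i(\nabla_{e_i}\varpi)(e_i,\cdot)=0$. With this and Claim \ref{curv} (ii), commuting derivatives gives
\[
\sum_i\nabla^3s(e_i,e_i,y)=\nabla_y\square s-2\sum_i\varpi(y,e_i)\nabla_{e_i}s.
\]
The first term on the right is zero. The second is orthogonal to $\nabla s$, because $\varpi$ is skew. Therefore
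\[
\square s_1=2\sum_{i,j}\nabla^2s(e_i,e_j)^2\geq0.
\]

Put $s_2:=(C-\square)^{-1}s_1$. Then $s_2>0$ and $\square s_2=(C-\square)^{-1}\square s_1\geq0$. The gauge $s_2^{-1}$ satisfies the hypothesis of Lemma \ref{key}, with $\chi=\square s_2$. Hence $\square s_2=0$, so $\square s_1=0$ and $\nabla^2s=0$. It follows that $s_1$ is a non-zero parallel section of $\ell^{-1}$. This finishes the proofs of Theorems \ref{null} and \ref{hol}. \qed

\section{Classification of compact $SL(2,\HH)$-manifolds}\label{S5}

In this section we prove Theorem \ref{class}. If $V$ has a parallel positive definite section, then $M$ is hyperk\"ahler. Assume that it has none. By Theorem \ref{hol}, there is a non-zero parallel null section $\nu\geq0$. We keep the notation of Subsection \ref{compl}, where now $a=m=0$ and $\beta=D\psi$.

\subsection{A splitting which is parallel along the leaves}

\begin{lemma}\label{split}
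One can choose $\nu'$ so that $\psi$ vanishes on $F$ and $D\psi=\nu\otimes w_0$, where $w_0$ is a parallel section of $W$.
\end{lemma}

\begin{proof}
The kernel of $\Delta$ on $W$ consists of the parallel sections. Its image is $\mu$-orthogonal to them, and since the index is zero, the image is the whole orthogonal complement. As $\la\nu,g\ra>0$, formula \eqref{change} lets us choose $\nu'$ and a parallel $w_0$ with
\[
\gamma:=\beta-\nu\otimes w_0\in g^\perp\otimes W.
\]
We have $\int\la\beta,\beta\ra=0$ by \eqref{N1}, and $\int\la\beta,\nu\otimes w_0\ra=0$ by \eqref{closed} with $b=\la\psi,w_0\ra$. Hence $\int\la\gamma,\gamma\ra=0$, and $\gamma=0$. Then $\Tr\beta=\la\nu,w_0\ra=0$, and \eqref{N2} gives $\la r,\nu\ra=0$. This means that $\psi$ vanishes on $F$.
\end{proof}

Let $N=\ker\nu'$, so that $TM=F\oplus N$, and let $h=\nu+\nu'$. We denote vectors in $F$ by $v,v'$, and vectors in $N$ by $X,Y$. Write $\nabla=\nabla^0+S$, where $\nabla^0$ preserves the splitting and $S$ is a 1-form with values in $\Hom_\HH(N,F)$. The connection $\nabla^0$ preserves $h,I,J,K$. The form $S$ corresponds to $\psi$ under the natural isomorphism $\Hom_\HH(N,F)\cong W$, so $S_v=0$.

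The torsion of $\nabla^0$ is $T(x,y)=S_yx-S_xy$, a section of $\Lambda^2N^*\otimes F$. It determines $S$, by the algebraic argument of Claim \ref{proj}. Since $h$ is not $\nabla$-parallel, $T\not\equiv0$. The leaves and the local leaf spaces are hyperk\"ahler 4-manifolds, hence Ricci-flat. Such a manifold is flat as soon as it has a non-zero parallel vector field.

\begin{proposition}\label{flatF}
The bundle $F$ is flat, and $\nabla^0_vS=0$ for $v\in F$.
\end{proposition}

\begin{proof}
By Claim \ref{proj} and the equation $S_v=0$, we have $R(v,v')X=0$ and $R(v,X)Y=(\nabla^0_vS)_XY$. The Bianchi identity shows that $R(X,v)v'$ is symmetric in $v,v'$. As $R(X,v)$ is skew-adjoint on $F$, it follows that $R(X,v)v'=0$. The Bianchi identity also gives
\[
(\nabla^0_vT)(X,Y)=R(X,Y)v.
\]
The bundle $N$ is flat along each leaf. For $X,Y$ parallel along a leaf, the last formula says that $T(X,Y)$ is a Killing field on that leaf. By Bochner's formula, the leafwise Laplacian of $|T|^2$ equals $2|\nabla^0_FT|^2$. Its integral vanishes by \eqref{closed}. Thus $\nabla^0_vT=0$, $\nabla^0_vS=0$ and $R(X,Y)v=0$.

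A leaf on which $T\neq0$ carries local parallel vector fields, so it is flat. Hence the curvature $R^F$ of $F$ vanishes on the support of $T$, which is a non-empty compact union of leaves. By the second Bianchi identity, $\nabla^0_XR^F=0$. Join any point to the support of $T$ by a shortest $h$-geodesic. It is orthogonal to $F$ at its end, hence everywhere, because the foliation is Riemannian. So $R^F=0$ on $M$.
\end{proof}

\subsection{The case when $N$ is flat}

Suppose that $N$ is flat, so that $\nabla^0$ is flat. In parallel frames, $S$ descends to a vector-valued 1-form on each local leaf space, which is an open set in $\R^4$. The form $dS$ is the curvature of $\nabla$, so it is anti-self-dual, and $d^*dS=0$. By Lemma \ref{split}, $d^*S$ is constant. Hence the coefficients of $S$ are harmonic. The maximum principle for $|S|^2$ gives $\nabla^0S=0$.

On the universal cover $\widetilde M$, a $\nabla^0$-parallel orthonormal frame now has constant structure functions, with $[N,N]\subset F$ and $F$ central. So $\widetilde M$ is a 2-step nilpotent Lie group, and $h,I,J,K$ are left-invariant. Each deck transformation is the composition of a left translation and an orthogonal automorphism. By Auslander's theorem \cite{Au}, the left translations form a subgroup of finite index in any discrete cocompact group of such maps. This is case (ii) of Theorem \ref{class}.

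\subsection{The case when $N$ is not flat}

Now $N$ has no non-zero parallel section over $\widetilde M$. By Proposition \ref{flatF}, the parallel sections of $F$ generate a locally free action of $\R^4$ on $\widetilde M$. The Lie derivative along such a section $v$ equals $\nabla_v$, so the action preserves $I,J,K,\nu,\nu'$. Let $A$ be the closure of its image in the isometry group of $(\widetilde M,h)$. This is a connected abelian group, normalized by $\pi_1(M)$. The quotient $Q=\widetilde M/A$ is a proper length space, on which $\pi_1(M)$ acts cocompactly.

\begin{lemma}
The space $Q$ is compact.
\end{lemma}

\begin{proof}
We follow Cheeger and Gromoll \cite{CG}. Let $h_t=\nu+t^2\nu'$, where $0<t\leq1$. The leaves are flat and totally geodesic, and the local leaf spaces are Ricci-flat. O'Neill's formulas \cite[Chapter 9]{Be} give $\operatorname{Ric}(h_t)\geq-Ct\,h_t$.

The $h_t$-distance $\delta$ to an $A$-orbit is realized by curves tangent to $N$, so it is independent of $t$. On $A$-invariant functions, the Laplacian of $h_t$ is the Laplacian $\Delta_B$ of the local leaf spaces. Laplacian comparison for $h_t$, in the limit $t\to0$, gives $\Delta_B\delta\leq7/\delta$ in the sense of distributions.

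If $Q$ is not compact, it contains a line. The two Busemann functions of this line lift to superharmonic functions on $\widetilde M$, whose sum is non-negative and vanishes somewhere. So they are harmonic, with gradient of length one. By Bochner's formula on the local leaf spaces, the gradient is a parallel section of $N$. This is a contradiction.
\end{proof}

An element $\zeta$ of the Lie algebra of $A$ induces Killing fields on the local leaf spaces. The function $\nu(\zeta,\zeta)$ descends to $Q$, so it attains its maximum. By Bochner's formula and the maximum principle, the $N$-component of $\zeta$ is parallel, hence zero. Thus the $A$-orbits are the leaves, and $Q$ is a compact non-flat hyperk\"ahler 4-orbifold. For the same reason $Q$ has no Killing fields, so its isometry group is finite.

Let $\Gamma\subset\pi_1(M)$ be the subgroup of finite index acting trivially on $Q$. An element of $\Gamma$ acts on a leaf, which is a quotient group of $\R^4$, by an affine map with linear part in $Sp(1)$. Such a map has a fixed point unless its linear part is trivial. Hence the $\R^4$-action descends to $\widetilde M/\Gamma$, and its orbits are the fibres of the map to $Q$. Its closure in the isometry group of $\widetilde M/\Gamma$ is a torus, acting effectively with the same orbits. This torus is therefore 4-dimensional. We have arrived at case (iii), and Theorem \ref{class} is proved. \qed

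\section{The quaternionic Calabi conjecture in dimension 8}\label{S6}

This section depends on Theorem \ref{hol}, but not on the classification.

\begin{theorem}\label{CY}
Let $M$ be a compact $SL(2,\HH)$-manifold, $g$ any hyperhermitian metric, and $f$ a smooth function. There are a unique constant $c>0$ and a smooth function $\phi$, unique up to an additive constant, such that
\begin{equation}\label{MA}
G:=g+\Hess\phi>0,\qquad\Omega_G^2=c\,e^f\,\Omega_g^2.
\end{equation}
If $g$ is HKT and $\int_M(e^f-1)\Omega_g^2\wedge\overline\Theta=0$, then $c=1$.
\end{theorem}

Evaluating \eqref{MA} at the extrema of $\phi$ gives $|\log c|\leq\max|f|$. We also use the known $C^0$ estimate: the oscillation of a solution is bounded in terms of $M$, $g$ and $\max|f|$. This is proved in \cite{AV2} for HKT metrics, and in \cite{Sr} for all hyperhermitian metrics. So we may assume that $0\leq\phi\leq b$, where $b$ is controlled.

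\begin{proposition}\label{C2}
A smooth solution of \eqref{MA} satisfies $C^{-1}g\leq G\leq Cg$, where $C$ depends only on $M$, $g$ and $\|f\|_{C^2}$.
\end{proposition}

\begin{proof}
We first construct metrics $h_t$, $0<t\leq1$, such that
\begin{equation}\label{almost}
|(\nabla_xh_t)(\xi,\xi)|+|(\nabla^2_{x,y}h_t)(\xi,\xi)|\leq Ct\,h_t(\xi,\xi)
\end{equation}
for all $\xi$ and all $g$-unit vectors $x,y$. If the section given by Theorem \ref{hol} is positive definite, take it as $h_t$. If it is a null section $\nu$, choose any null $\nu'$ with $\la\nu,\nu'\ra=1$, and put $h_t=\nu+t^2\nu'$. The derivatives of $\nu'$ are orthogonal to $\nu$, so their restrictions to $F=\ker\nu$ vanish. Write $\xi=v+X$ with $v\in F$ and $X\in\ker\nu'$. The left side of \eqref{almost} is then at most $Ct^2(|v||X|+|X|^2)$, while $h_t(\xi,\xi)$ is comparable to $t^2|v|^2+|X|^2$. This proves \eqref{almost}.

Consider the elliptic operator $\mathcal L=\la\Hess(\cdot),G\ra$, and put $\tau=\la G,g\ra$. The equation prescribes $\la G,G\ra$, so $\tau\geq C^{-1}$. The norm of $G$ is comparable to $\tau$, and
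\begin{equation}\label{Lphi}
\mathcal L\phi=\la G,G\ra-\tau\leq C-\tau.
\end{equation}
The function $\la G,G\ra^{1/2}$ is concave on the positive cone. Differentiating the equation twice therefore gives
\[
\sum_L\la\nabla^2_{L\xi,L\xi}G,G\ra\geq-C\,g(\xi,\xi).
\]
By Claim \ref{curv} (iii), the tensor $\Hess G\in V\otimes V$ is symmetric up to the bounded term $\Hess g$. Exchanging its two factors, we obtain
\begin{equation}\label{LG}
(\mathcal LG)(\xi,\xi)\geq-C\tau\,g(\xi,\xi).
\end{equation}

Let $\chi=2-e^{-\phi}$, so that $1\leq\chi\leq2$, and let $\Lambda$ be the smallest number with $G\leq\Lambda\chi h_t$ on $M$. Equality holds on some non-zero vector $\xi$ at some point. Extend $\xi$ by parallel transport along the geodesics of $\nabla$ issuing from that point, and put $H=h_t(\xi,\xi)$. At that point,
\begin{equation}\label{maxp}
(\mathcal LG)(\xi,\xi)\leq\Lambda\,\mathcal L(\chi H).
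\end{equation}
The symbol $P$ of $\mathcal L$ is a positive form on covectors, of norm at most $C\tau$. Completing the square and using \eqref{almost} and \eqref{Lphi}, we get
\begin{align*}
\mathcal L(\chi H)&=\chi\mathcal LH+e^{-\phi}\big(2P(dH,d\phi)-HP(d\phi,d\phi)+H\mathcal L\phi\big)\\
&\leq\chi\mathcal LH+e^{-\phi}\big(H^{-1}P(dH,dH)+H\mathcal L\phi\big)\\
&\leq H\big(C_1t\tau-e^{-b}\tau+C_1\big),
\end{align*}
with $C_1$ independent of $t$. Fix $t$ so that $C_1t\leq e^{-b}/2$. Now $h_t$ is comparable to $g$, with controlled constants.

If $\tau\leq4C_1e^b$ at our point, then $G$ is bounded there, and so $\Lambda\leq C$. Otherwise \eqref{LG} and \eqref{maxp} give $\frac14e^{-b}\Lambda H\tau\leq C\tau\,g(\xi,\xi)$, and again $\Lambda\leq C$. Thus $G\leq Cg$ on $M$. The lower bound follows, because the determinant of $G$ is prescribed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{CY}]
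By Proposition \ref{C2}, $\tr_g\nabla^2\phi$ is bounded, so $\phi$ is bounded in $C^{1,1/2}$. The reverse Cauchy--Schwarz inequality allows us to write \eqref{MA} as
\[
\inf_k\,\la g+\Hess\phi,k\ra=\big(c\,e^f\la g,g\ra\big)^{1/2},
\]
where $k$ runs through the positive forms with $\la k,k\ra=1$. The infimum is attained at a multiple of $G$. By Proposition \ref{C2}, we may therefore restrict $k$ to a fixed compact set, in a local orthonormal frame of $V$. Treat the first derivatives of $\phi$ as H\"older coefficients. The equation is then concave and uniformly elliptic in the coordinate Hessian of $\phi$, and depends on the point in a H\"older way. The Evans--Krylov theorem and Caffarelli's Schauder theory \cite[Theorems 6.6 and 8.1]{CC} give a $C^{2,\alpha}$ bound for some $\alpha>0$. Differentiating \eqref{MA} then bounds all derivatives of $\phi$.

Now replace $f$ by $sf$, with $0\leq s\leq1$. The set of $s$ for which a solution exists contains $0$, and is closed by these estimates. The operator $\mathcal L$ has index zero, its kernel consists of constants, and its image contains no positive function. So the linearization in $(\phi,c)$ is invertible modulo additive constants, and the set is open. This proves existence.

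For two solutions $(\phi,c)$ and $(\phi',c')$, comparison at the extrema of $\phi-\phi'$ gives $c=c'$. Then $\la\Hess(\phi-\phi'),G+G'\ra=0$, so $\phi-\phi'$ is constant.

Finally, $\Omega_G=\Omega_g+2\partial\partial_J\phi$. If $\partial\Omega_g=0$, then $\Omega_G^2-\Omega_g^2$ is $\partial$-exact. Multiplying \eqref{MA} by $\overline\Theta$ and integrating, we get $c=1$ under the stated normalization. Every holomorphic $(4,0)$-form on $M$ is a constant multiple of $\Theta$, so Theorem \ref{introCY} follows.
\end{proof}

{\small
\begin{thebibliography}{GLV}

\bibitem[Al]{Al} S. Alesker, {\em Solvability of the quaternionic Monge--Amp\`ere equation on compact manifolds with a flat hyperK\"ahler metric}, Adv. Math. 241 (2013).

\bibitem[AS]{AS} S. Alesker, E. Shelukhin, {\em A uniform estimate for general quaternionic Calabi problem} (with an appendix by D. Barlet), Adv. Math. 316 (2017).

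\bibitem[AV1]{AV1} S. Alesker, M. Verbitsky, {\em Plurisubharmonic functions on hypercomplex manifolds and HKT-geometry}, J. Geom. Anal. 16 (2006).

\bibitem[AV2]{AV2} S. Alesker, M. Verbitsky, {\em Quaternionic Monge--Amp\`ere equation and Calabi problem for HKT-manifolds}, Israel J. Math. 176 (2010).

\bibitem[Au]{Au} L. Auslander, {\em Bieberbach's theorems on space groups and discrete uniform subgroups of Lie groups}, Ann. of Math. 71 (1960).

\bibitem[Be]{Be} A. Besse, {\em Einstein manifolds}, Springer, 1987.

\bibitem[CC]{CC} L. Caffarelli, X. Cabr\'e, {\em Fully nonlinear elliptic equations}, AMS Colloquium Publications 43, 1995.

\bibitem[CT]{CT} J. Carlson, D. Toledo, {\em On fundamental groups of class VII surfaces}, Bull. London Math. Soc. 29 (1997).

\bibitem[CG]{CG} J. Cheeger, D. Gromoll, {\em The splitting theorem for manifolds of nonnegative Ricci curvature}, J. Differential Geom. 6 (1971).

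\bibitem[Co]{Co} K. Corlette, {\em Flat $G$-bundles with canonical metrics}, J. Differential Geom. 28 (1988).

\bibitem[De]{De} J.-P. Demailly, {\em On the Frobenius integrability of certain holomorphic $p$-forms}, in: Complex Geometry (G\"ottingen, 2000), Springer, 2002.

\bibitem[DS]{DS} S. Dinew, M. Sroka, {\em On the Alesker--Verbitsky conjecture on hyperK\"ahler manifolds}, Geom. Funct. Anal. 33 (2023).

\bibitem[Do]{Do} S. Donaldson, {\em Twisted harmonic maps and the self-duality equations}, Proc. London Math. Soc. 55 (1987).

\bibitem[DF]{DF} I. Dotti, A. Fino, {\em Hypercomplex eight-dimensional nilpotent Lie groups}, J. Pure Appl. Algebra 184 (2003).

\bibitem[Ga]{Ga} P. Gauduchon, {\em Le th\'eor\`eme de l'excentricit\'e nulle}, C. R. Acad. Sci. Paris 285 (1977).

\bibitem[GTV]{GTV} G. Gentili, A. Trusiani, L. Vezzoni, {\em Continuous solutions to the quaternionic Monge--Amp\`ere equation on locally flat HKT manifolds}, arXiv:2609.21528.

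\bibitem[GV1]{GV1} G. Gentili, L. Vezzoni, {\em The quaternionic Calabi conjecture on abelian hypercomplex nilmanifolds viewed as tori fibrations}, arXiv:2006.05773.

\bibitem[GV2]{GV2} G. Gentili, L. Vezzoni, {\em HKT geometry on locally conformally hyperk\"ahler manifolds}, arXiv:2610.07897.

\bibitem[GLV]{GLV} G. Grantcharov, M. Lejmi, M. Verbitsky, {\em Existence of HKT metrics on hypercomplex manifolds of real dimension 8}, Adv. Math. 320 (2017).

\bibitem[HL]{HL} F. R. Harvey, H. B. Lawson, {\em An introduction to potential theory in calibrated geometry}, Amer. J. Math. 131 (2009).

\bibitem[JY]{JY} J. Jost, S.-T. Yau, {\em A nonlinear elliptic system for maps from Hermitian to Riemannian manifolds and rigidity theorems in Hermitian geometry}, Acta Math. 170 (1993).

\bibitem[La]{La} A. Lamari, {\em Courants k\"ahl\'eriens et surfaces compactes}, Ann. Inst. Fourier 49 (1999).

\bibitem[Ob]{Ob} M. Obata, {\em Affine connections on manifolds with almost complex, quaternion or Hermitian structure}, Japan. J. Math. 26 (1956).

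\bibitem[Sa]{Sa} J. H. Sampson, {\em Applications of harmonic maps to K\"ahler geometry}, Contemp. Math. 49 (1986).

\bibitem[Si]{Siu} Y.-T. Siu, {\em The complex-analyticity of harmonic maps and the strong rigidity of compact K\"ahler manifolds}, Ann. of Math. 112 (1980).

\bibitem[So]{So} A. Soldatenkov, {\em Holonomy of the Obata connection on $SU(3)$}, Int. Math. Res. Not. (2012).

\bibitem[Sr]{Sr} M. Sroka, {\em Sharp uniform bound for the quaternionic Monge--Amp\`ere equation on hyperhermitian manifolds}, Calc. Var. Partial Differential Equations 63 (2024).

\bibitem[Sw]{Sw} A. Swann, {\em Twisting Hermitian and hypercomplex geometries}, Duke Math. J. 155 (2010).

\bibitem[To]{To} F. Touzet, {\em Uniformisation de l'espace des feuilles de certains feuilletages de codimension un}, Bull. Braz. Math. Soc. 44 (2013).

\bibitem[UY]{UY} K. Uhlenbeck, S.-T. Yau, {\em On the existence of Hermitian--Yang--Mills connections in stable vector bundles}, Comm. Pure Appl. Math. 39 (1986).

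\bibitem[V1]{V:can} M. Verbitsky, {\em Hypercomplex manifolds with trivial canonical bundle and their holonomy}, in: Moscow Seminar on Mathematical Physics II, AMS, 2007.

\bibitem[V2]{V:bal} M. Verbitsky, {\em Balanced HKT metrics and strong HKT metrics on hypercomplex manifolds}, Math. Res. Lett. 16 (2009).

\bibitem[V3]{V:q} M. Verbitsky, {\em Plurisubharmonic functions in calibrated geometry and $q$-convexity}, Math. Z. 264 (2010); arXiv:0712.4036.

\end{thebibliography}
}

\end{document}
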